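\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{What one level set of a difference quotient measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Difference quotients, $K$-functional, Marcinkiewicz space, gap potential, Hopf invariant, extension of traces}

\begin{document}

\begin{abstract}
We show that the measure of a single level set in the Brezis--Van Schaftingen--Yung formula is equivalent, at every height, to the $K$-functional of a pair $(L^q,\dot W^{1,p})$. For maps from $\Sp^N$ into a compact manifold, a single level set bounds linearly the least $W^{1,N}$ energy in the homotopy class. As consequences we obtain the sharp estimate of the Hopf invariant in all critical fractional Sobolev spaces, and a weak-type extension theorem with a polynomial instead of an exponential bound.
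\end{abstract}

\maketitle

\section{Introduction}

Given a measurable function $u$ on $\R^N$ and parameters $1\le p<\infty$, $\gamma\ne0$, $\lambda>0$, set
\[
E_\lambda(u):=\bigl\{(x,y): x\neq y,\ |u(x)-u(y)|>\lambda|x-y|^{1+\gamma/p}\bigr\},
\qquad
\dif\nu_\gamma:=|x-y|^{\gamma-N}\dif x\dif y .
\]
When $\gamma=N$, the measure $\nu_\gamma$ is the Lebesgue measure on $\R^{2N}$. In this case Brezis, Van Schaftingen and Yung \cite{BVY} discovered that $\sup_\lambda\lambda^p\nu_\gamma(E_\lambda(u))$ is comparable to $\|\nabla u\|_{L^p}^p$, even when $p=1$. Together with Seeger \cite{BSVY} they extended this to other values of $\gamma$; the case $\gamma=-p$ goes back to Nguyen \cite{N06}. We shall use the following part of \cite[Theorems 1.3 and 1.4]{BSVY}: if $1\le p<\infty$ and $\gamma\notin[-1,0]$, then
\begin{equation}\label{eq:BSVY}
\lambda^p\nu_\gamma(E_\lambda(v))\le C(N,p,\gamma)\,\|\nabla v\|_{L^p}^p
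\qquad\forall\lambda>0,\ \forall v\in\dot W^{1,p}(\R^N).
\end{equation}
Here $\dot W^{1,p}$ consists of the locally integrable functions whose gradient is in $L^p$.

These formulas involve a supremum or a limit in $\lambda$. Less is known about one fixed level. Nguyen \cite{N11} proved Poincar\'e-type inequalities for $\gamma=-p$, building on \cite{BN}. Gobbino and Picenni \cite{GP} obtained lower bounds along any sequence $\lambda\to\infty$ for $\gamma>0$, answering questions from \cite{Br,BSVY}. Recent work gives further Poincar\'e and truncated-difference inequalities \cite{Pi,DYYZ}, as well as $\Gamma$-convergence \cite{LYYYZ}. The first purpose of this paper is to determine, up to constants, what $\nu_\gamma(E_\lambda(u))$ is for each individual $\lambda$.

The second purpose is topological. When $p=-\gamma=N$, the measure of $E_\lambda(u)$ is conformally invariant and is known as the gap potential. It controls the degree of a map from $\Sp^N$ to itself \cite{BBN,N17}. Van Schaftingen \cite{VS} asked whether it controls the Hopf invariant with the natural power; even for fractional Sobolev norms this was known only for $s$ close to $1$ \cite{SVS}. We show that the gap potential controls every homotopy invariant that the Sobolev energy controls, with the same bound.

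Here is our first result.

\begin{theorem}\label{thm:K}
Let $N\ge1$, $1\le p<\infty$ and $\gamma\in\R\setminus[-p,0]$. Define $q\in(0,\infty)$ by $\frac1q=\frac1p+\frac1\gamma$, and set
\[
K_\lambda(u):=\inf\Bigl\{\|\nabla v\|_{L^p}^p+\lambda^{p-q}\|u-v\|_{L^q}^q : v\in\dot W^{1,p}(\R^N)\Bigr\}.
\]
There are constants $c,C>0$, depending only on $N$, $p$ and $\gamma$, such that
\begin{equation}\label{eq:K}
c\,K_\lambda(u)\le\lambda^p\nu_\gamma(E_\lambda(u))\le C\,K_\lambda(u)
\end{equation}
for every measurable $u\colon\R^N\to\R$ and every $\lambda>0$.
\end{theorem}

At the endpoint $\gamma=-p$ one has $q=\infty$, and the natural analogue of the lower bound fails when $p=N$ (Remark~\ref{rem:fail}). Our second result is that it survives up to homotopy. Let $\Y$ be a smooth closed submanifold of a Euclidean space. For a continuous map $u\colon\Sp^N\to\Y$, put
\[
\Lambda_\delta(u):=\iint\limits_{|u(x)-u(y)|>\delta}\frac{\delta^N}{|x-y|^{2N}}\dif x\dif y,
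\qquad
\E(u):=\inf_{v\simeq u}\int_{\Sp^N}|\nabla v|^N,
\]
where $v\simeq u$ means that $v\colon \Sp^N\to\Y$ is smooth and freely homotopic to $u$.

\begin{theorem}\label{thm:H}
Let $N\ge2$. There are $\delta_0,c,C>0$, depending only on $N$ and $\Y$, such that for every continuous $u\colon\Sp^N\to\Y$ and every $0<\delta\le\delta_0$,
\begin{equation}\label{eq:H}
c\,\E(u)\le\Lambda_\delta(u)
\qquad\text{and}\qquad
\inf_{v\simeq u}\Lambda_\delta(v)\le C\,\E(u).
\end{equation}
\end{theorem}

Let us comment on these statements.

First, Theorem~\ref{thm:K} contains the equivalence of \cite{BVY}, which is the case $\gamma=N$, $q=Np/(N+p)$. Indeed, $K_\lambda(u)$ is monotone in $\lambda$. If it stays bounded as $\lambda^{p-q}\to\infty$, then almost minimizers $v$ satisfy $\|u-v\|_{L^q}\to0$, so that $u\in\dot W^{1,p}$ (or $\dot{BV}$ when $p=1$). This also recovers, apart from its explicit constant, the lower bound of \cite{GP} on $\R^N$. Moreover \eqref{eq:K} shows that level sets obey a doubling law: $\nu_\gamma(E_{\lambda/2}(u))\le C\nu_\gamma(E_\lambda(u))$ for all $u$ and $\lambda$.

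Second, read from right to left, \eqref{eq:K} computes the $K$-functional of $(L^q,\dot W^{1,p})$, in its power form, for every $q\in(0,\infty)$ other than $p$. For $q=p$ the classical answer is the modulus of continuity. Earlier descriptions for $q\neq p$ use wavelets or packings of cubes \cite{CDPX,KK}; see also \cite{CDDD,DSSVY} for the corresponding interpolation spaces. For example, $p=1$ and $\gamma=-2$ give the minimum of the Rudin--Osher--Fatemi functional in every dimension:
\[
\inf_v\Bigl\{\|\nabla v\|_{L^1}+\frac1\lambda\|u-v\|_{L^2}^2\Bigr\}
\approx\iint\limits_{|u(x)-u(y)|\,|x-y|>\lambda}\frac{\lambda}{|x-y|^{N+2}}\dif x\dif y .
\]
No maximal inequality is used in the proof of the lower bound in \eqref{eq:K}, and $p=1$ needs no separate argument. We do not treat the range $-p<\gamma<0$.

Third, it was shown in \cite{VS} that maps with a bounded gap potential decompose into boundedly many bubbles from finitely many homotopy classes. That argument, like those of \cite{PVS,BuVS}, merges hyperbolic balls and loses an exponential. The new point in Theorem~\ref{thm:H} is the linear bound, which holds with no assumption on the topology of $\Y$.

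Theorem~\ref{thm:K} is proved in Section~\ref{sec:K} and Theorem~\ref{thm:H} in Section~\ref{sec:H}. In Section~\ref{sec:Hopf} we deduce the estimate of the Hopf invariant. In Section~\ref{sec:ext} we use the same tools to obtain a polynomial weak-type bound for the extension of traces. Throughout, $\M$ is the Hardy--Littlewood maximal operator.

\section{Proof of Theorem \ref{thm:K}}\label{sec:K}

We write $b:=\gamma/p$, so that $1+b=\gamma/q$ and $1+1/b=p/q$.

The upper bound is short. If $u=v+w$, then $E_\lambda(u)\subseteq E_{\lambda/2}(v)\cup E_{\lambda/2}(w)$. The first set is estimated by \eqref{eq:BSVY}. On the second, $|w(x)|$ or $|w(y)|$ exceeds $\frac\lambda4|x-y|^{\gamma/q}$. As in \cite{GY},
\[
\nu_\gamma\bigl(\{(x,y):|x-y|^\gamma<(4|w(x)|/\lambda)^q\}\bigr)=\frac{|\Sp^{N-1}|}{|\gamma|}\Bigl(\frac4\lambda\Bigr)^q\|w\|_{L^q}^q ,
\]
and the upper bound follows.

The lower bound rests on a one-dimensional statement about functions whose increments are controlled only at scales that vary irregularly from point to point. The case $b=-1$, a relative of a lemma of Bourgain and Nguyen \cite{BN}, will serve in Section~\ref{sec:H}.

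\begin{proposition}\label{prop:line}
Let $b>0$ or $b\le-1$. Let $g\colon[0,L]\to(0,\infty]$ be lower semicontinuous, and let $f$ be a map from $[0,L]$ to a Euclidean space such that, for every $r>0$,
\begin{equation}\label{eq:hyp}
|f(s)-f(t)|\le r^{1+b}\quad\text{whenever }|s-t|\le r\text{ and }\max\{g(s),g(t)\}\le r^b .
\end{equation}
Then, with $C=C(b)$,
\begin{align}
|f(L)-f(0)|&\le C\Bigl(g(0)^{1+1/b}+g(L)^{1+1/b}+\int_0^Lg\Bigr)&&\text{if }b\ne-1,\label{eq:line1}\\
|f(L)-f(0)|&\le C\Bigl(1+Lg(0)+Lg(L)+\int_0^Lg\Bigr)&&\text{if }b=-1.\label{eq:line2}
\end{align}
\end{proposition}

\begin{proof}
We may assume that the right-hand sides are finite. For $k\in\mathbb Z$ set
\[
F_k:=\{g\le2^k\},\qquad r_k:=2^{k/b},\qquad w_k:=2^kr_k=2^{k(1+1/b)} .
\]
The sets $F_k$ are closed, and $w_k$ is nondecreasing in $k$. By \eqref{eq:hyp}, the values of $f$ at two points of $F_k$ at distance at most $r_k$ differ by at most $w_k$. For an interval $I$ with endpoints $s,t$, let $\omega(I):=|f(t)-f(s)|$. We claim that if the endpoints of $I$ belong to $F_k$, then
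\begin{equation}\label{eq:claim}
\omega(I)\le w_k+3\cdot2^k|I|+C\int_Ig .
\end{equation}

Call a component of $I\setminus F_k$ a \emph{$k$-gap} if it is longer than $r_k$. Removing the $k$-gaps from $\bar I$ leaves at most $1+|I|/r_k$ closed intervals with endpoints in $F_k$. We cross such an interval $I'$ from left to right, always moving to the farthest point of $F_k\cap I'$ within distance $r_k$. Two consecutive steps advance by more than $r_k$, so at most $1+2|I'|/r_k$ steps are needed. Therefore
\begin{equation}\label{eq:step}
\omega(I)\le w_k+3\cdot2^k|I|+\sum_{I''\ k\text{-gap}}\omega(I'').
\end{equation}
The endpoints of a $k$-gap lie in $F_{k+1}$. We may thus apply \eqref{eq:step} to each $k$-gap with $k+1$ in place of $k$, and iterate.

The $j$-gaps obtained in this way are disjoint subsets of $I\cap\{g>2^j\}$. If there is one, then $w_j\le\int_{\{g>2^j\}}g$. This is impossible for large $j$, so the iteration stops. A $j$-gap $I''$ also satisfies $w_{j+1}\le2^{1/b}\,2^{j+1}|I''|$. Hence the last sum in \eqref{eq:step} is at most
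\[
(3+2^{1/b})\sum_{j\ge k}2^{j+1}\,|I\cap\{g>2^j\}|\le4(3+2^{1/b})\int_Ig ,
\]
which proves \eqref{eq:claim}.

If $b=-1$, then $w_k=1$. We obtain \eqref{eq:line2} from \eqref{eq:claim} with $I=[0,L]$ and $2^{k-1}<\max\{g(0),g(L)\}\le2^k$.

Suppose that $b\ne-1$. Since $g$ has a positive minimum, there is a least $k_*$ with $F_{k_*}\ne\emptyset$. For $k\ge k_*$ let $s_k:=\min F_k$ and $t_k:=\max F_k$. Let $k_0$ and $k_1$ be the least integers with $0\in F_{k_0}$ and $L\in F_{k_1}$. Then $[0,L]$ is divided into the intervals
\[
[s_k,s_{k-1}]\quad(k_*<k\le k_0),\qquad[s_{k_*},t_{k_*}],\qquad[t_{k-1},t_k]\quad(k_*<k\le k_1).
\]
Each of these intervals $I$, with its index $k$, has its endpoints in $F_k$, while its interior misses $F_{k-1}$. Thus $2^k|I|\le2\int_Ig$, and \eqref{eq:claim} gives $\omega(I)\le w_k+C\int_Ig$. Because $1+1/b>0$, we have $\sum_{k\le k_0}w_k\le Cg(0)^{1+1/b}$, and similarly for $k_1$ and $g(L)$. Summing over the intervals gives \eqref{eq:line1}.
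\end{proof}

The next proposition extracts a suitable $g$ from one level set. It is important that its conclusion holds for \emph{all} pairs of points, since it can then be restricted to any path.

\begin{proposition}\label{prop:g}
Let $\gamma\ne0$ and $1\le p<\infty$. Let $u$ be a Borel map from $\R^N$ to a Euclidean space, and suppose that $\nu_\gamma(E_1(u))<\Lambda<\infty$. There is a lower semicontinuous $g\colon\R^N\to(0,\infty]$ with $\int g^p\le C\Lambda$ such that, for every $r>0$,
\[
|u(x)-u(y)|\le C_1r^{1+b}\quad\text{whenever }|x-y|\le r\text{ and }\max\{g(x),g(y)\}\le r^b .
\]
The constants depend only on $N$, $p$ and $\gamma$.
\end{proposition}

\begin{proof}
Let
\[
m(x):=\int_{\R^N}\mathbf 1_{E_1(u)}(x,z)\,|x-z|^{\gamma-N}\dif z,
\]
so that $\int m<\Lambda$. By the Vitali--Carath\'eodory theorem there is a positive lower semicontinuous $h\ge m$ with $\int h\le\Lambda$. Set $g:=(C_0h)^{1/p}$, where $C_0$ is to be chosen.

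Let $x,y,r$ be as in the statement; then $m(x),m(y)\le r^\gamma/C_0$. Every point of the annulus $Z:=\{z:2r\le|z-x|\le3r\}$ is at distance between $r$ and $4r$ from both $x$ and $y$. The set of $z\in Z$ such that $(x,z)$ or $(y,z)$ belongs to $E_1(u)$ therefore has measure at most
\[
\max\{1,4^{N-\gamma}\}\,r^{N-\gamma}\bigl(m(x)+m(y)\bigr)\le2\max\{1,4^{N-\gamma}\}\,r^N/C_0 .
\]
This is less than $|Z|$ if $C_0$ is large. For any remaining $z\in Z$,
\[
|u(x)-u(y)|\le|x-z|^{1+b}+|y-z|^{1+b}\le C_1r^{1+b}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}, the lower bound]
Replacing $u$ by $u/\lambda$, we may take $\lambda=1$. We may also assume that $u$ is Borel and that $\nu_\gamma(E_1(u))<\Lambda<\infty$. Take $g$ from Proposition~\ref{prop:g}, and put
\[
X:=\{g<\infty\},\qquad a:=g^{p/q},\qquad d(x,y):=\inf_\sigma\int_\sigma g ,
\]
where $\sigma$ runs over the polygonal paths from $x$ to $y$. If $\sigma$ is parametrized by arclength, then $C_1^{-1}u\circ\sigma$ and $g\circ\sigma$ satisfy \eqref{eq:hyp}. By \eqref{eq:line1},
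\begin{equation}\label{eq:path}
|u(x)-u(y)|\le C_2\bigl(a(x)+a(y)+d(x,y)\bigr)\qquad\forall x,y\in X .
\end{equation}
For $x\in X$, define
\[
v(x):=\inf_{y\in X}\bigl(u(y)+C_2a(y)+C_2d(x,y)\bigr).
\]
The choice $y=x$ gives $v\le u+C_2a$, and \eqref{eq:path} gives $v\ge u-C_2a$. Consequently
\begin{equation}\label{eq:v}
|u-v|^q\le Cg^p\quad\text{on }X,\qquad|v(x)-v(y)|\le C_2d(x,y)\quad\forall x,y\in X .
\end{equation}

It remains to check, by a standard argument, that $v$ is a Sobolev function. Polar coordinates give
\[
\fint_{B(x,R)}\Bigl(\int_{[x,z]}g\Bigr)\dif z\le CR\,\M g(x).
\]
Averaging over the paths $[x,z]\cup[z,y]$ with $z\in B(x,|x-y|)$, we find that $d(x,y)\le C|x-y|(\M g(x)+\M g(y))$. So $v$ is Lipschitz on each set $X\cap\{\M g\le t\}$. These sets exhaust almost all of $\R^N$, hence $v$ is measurable. The same polar estimate, at one point of $X$ where $\M g$ is finite, shows that $v\in L^1_{\mathrm{loc}}$.

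Finally, for a unit vector $e$ and $\tau>0$ we have $|v(x+\tau e)-v(x)|\le C_2\int_0^\tau g(x+se)\dif s$ for almost every $x$. Letting $\tau\to0$ yields $|\int v\,\partial_e\varphi|\le C_2\int g|\varphi|$ for every test function $\varphi$. Thus $|\nabla v|\le Cg$. Together with \eqref{eq:v}, this gives $K_1(u)\le C\int g^p\le C\Lambda$. We conclude by letting $\Lambda$ decrease to $\nu_\gamma(E_1(u))$.
\end{proof}

\section{Proof of Theorem \ref{thm:H}}\label{sec:H}

Both $\Lambda_\delta$ and $\int|\nabla v|^N$ are invariant under stereographic projection. We therefore regard maps on $\Sp^N$ as maps on $\R^N$ with a limit at infinity, and then $\Lambda_\delta(u)=\delta^N\nu_{-N}(E_\delta(u))$ with $p=N$. The second inequality in \eqref{eq:H} follows from \eqref{eq:BSVY}, applied to each component of $v$. We turn to the first.

Fix $\eta_0>0$ such that the nearest point projection $\Pi$ onto $\Y$ is smooth, with $|D\Pi|\le2$, on the $2\eta_0$-neighbourhood of $\Y$. Following \cite{BBM,BBN}, we extend $u$ to the half-space by averaging:
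\[
U(x,t):=\int_{\R^N}u(x-ty)\varphi(y)\dif y ,
\]
where $\varphi\in C_c^\infty(B(0,1))$ is fixed, nonnegative and of integral $1$. Then
\begin{equation}\label{eq:osc}
\dist(U(x,t),\Y)+t|\nabla U(x,t)|\le C\fint_{B(x,t)}\fint_{B(x,t)}|u(y)-u(z)|\dif y\dif z .
\end{equation}
Our first step locates the region where $U$ leaves $\Y$. Bounds of this kind appear in \cite{N17,VS}; we derive the form we need from Section~\ref{sec:K}.

\begin{proposition}\label{prop:bad}
Let $N\ge2$ and $\eta>0$. There are $\delta_0,C>0$ with the following property. If $u\colon\R^N\to\Y$ is measurable, $0<\delta\le\delta_0$ and $\Lambda_\delta(u)<\infty$, then there are points $(x_i,t_i)\in\R^N\times(0,\infty)$, $1\le i\le J$, with $0\le J\le C\Lambda_\delta(u)$, such that
\[
\dist(U(x,t),\Y)+t|\nabla U(x,t)|\le\eta
\]
outside the boxes $T_i:=\{(x,t):|x-x_i|\le\sqrt N\,t_i,\ t_i/2\le t\le t_i\}$.
\end{proposition}

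\begin{proof}
Let $\Lambda>\Lambda_\delta(u)$. Apply Proposition~\ref{prop:g} to a Borel representative of $u/\delta$, with $p=-\gamma=N$, and then \eqref{eq:line2} on segments. After multiplication by $\delta$, we get a function $g$ with $\int g^N\le C\Lambda$ and
\[
|u(y)-u(z)|\le C\Bigl(\delta+|y-z|\bigl(g(y)+g(z)\bigr)+\int_{[y,z]}g\Bigr)\qquad\forall y,z\in\R^N .
\]
Averaging in $y$ and $z$ bounds the right-hand side of \eqref{eq:osc} by $C(\delta+t\fint_{B(x,t)}g)$; this is Nguyen's Poincar\'e inequality \cite{N11} in a slightly different form.

Call a dyadic cube $Q$ of side $\ell(Q)$ \emph{bad} if $\ell(Q)\fint_{3Q}g\ge\delta_0$. Let $x_i$ and $t_i$ be the centres and the sides of the bad cubes. Given $(x,t)$, let $Q$ be the dyadic cube containing $x$ with $t\le\ell(Q)<2t$; then $B(x,t)\subseteq3Q$. If $Q$ is bad, then $(x,t)$ lies in the corresponding box. Otherwise \eqref{eq:osc} is at most $C\delta_0$, which is at most $\eta$ for small $\delta_0$.

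On a bad cube, $\M g\ge c\delta_0/\ell(Q)$. Summing a geometric series and using the maximal theorem in $L^N$, we obtain
\[
J=\int_{\R^N}\sum_{Q\ni x,\ Q\text{ bad}}\ell(Q)^{-N}\dif x\le C\delta_0^{-N}\int_{\R^N}(\M g)^N\le C\Lambda .
\]
Since $J$ is an integer, it suffices to take $\Lambda$ close enough to $\Lambda_\delta(u)$.
\end{proof}

Suppose that $J\ge1$, and set
\[
r(x):=\min_i\bigl(t_i+|x-x_i|\bigr),\qquad\varepsilon:=\frac1{4(1+\sqrt N)} .
\]
The function $r$ is $1$-Lipschitz, and
\begin{equation}\label{eq:T}
\varepsilon\bigl(t_i+|x-x_i|\bigr)\le t_i/4\le t/2\qquad\forall(x,t)\in T_i .
\end{equation}
Hence the region $\{t\le\varepsilon r(x)\}$ meets no box. We shall restrict $\Pi\circ U$ to the graph of $\varepsilon r$, which gives a map with gradient $O(1/r)$. Although $\int r^{-N}$ is not bounded in terms of $J$, the excess comes only from a family of round annuli, as we now show.

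Fix $\Theta\ge100$, and let $d_{ij}:=t_i+t_j+|x_i-x_j|$, also when $i=j$. Note that $d_{ik}\le d_{ij}+d_{jk}$. For a nonempty $S\subseteq\{1,\dots,J\}$, choose a point $a_S$ among the $x_i$ with $i\in S$, and set
\[
\rho_S:=\max_{i,j\in S}d_{ij},\qquad R_S:=\min_{i\in S,\,j\notin S}d_{ij},
\]
with $R_S=\infty$ for the full set. We call $S$ a \emph{cluster} if $R_S\ge\Theta\rho_S$. Its ball and its \emph{neck} are
\[
B_S:=\{x:|x-a_S|\le R_S/4\},\qquad A_S:=\{x\in B_S:|x-a_S|\ge2\rho_S\}.
\]
The counting argument below is modelled on greedy orderings and net-trees in computational geometry \cite{Go,HM}.

\begin{proposition}\label{prop:neck}
\leavevmode
\begin{enumerate}
\item[(a)] Any two clusters are nested or disjoint, so there are at most $2J$ of them. If $S'\subsetneq S$ are clusters, then $R_{S'}\le\rho_S$ and $B_{S'}\subseteq B_S\setminus A_S$. If they are disjoint, then $|a_S-a_{S'}|\ge\frac34\max\{R_S,R_{S'}\}$, and so $B_S\cap B_{S'}=\emptyset$.
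\item[(b)] For a cluster $S$, we have $t_j+|x-x_j|\ge R_S/2$ whenever $x\in B_S$ and $j\notin S$. Moreover $r(x)\ge|x-a_S|/2$ on $A_S$.
\item[(c)] The integral of $r^{-N}$ over the complement of all the necks is at most $C(N,\Theta)J$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) If $S$ and $S'$ intersect and neither contains the other, then $R_S\le\rho_{S'}$ and $R_{S'}\le\rho_S$. This is impossible for clusters. If $S'\subsetneq S$, then $R_{S'}\le\rho_S$ and $|a_S-a_{S'}|\le\rho_S$, which gives the inclusion. If $S\cap S'=\emptyset$, write $a_S=x_i$ and $a_{S'}=x_j$. Then $d_{ij}\ge\max\{R_S,R_{S'}\}$ and $t_i+t_j\le(\rho_S+\rho_{S'})/2\le d_{ij}/\Theta$.

(b) With $a_S=x_i$, we have
\[
t_j+|x-x_j|\ge d_{ij}-t_i-|x-a_S|\ge R_S-\rho_S/2-R_S/4\ge R_S/2 .
\]
If instead $j\in S$ and $x\in A_S$, then $|x-x_j|\ge|x-a_S|-\rho_S\ge|x-a_S|/2$.

(c) Renumber the points greedily: for each $k\ge2$, the $k$-th point maximizes $\min_{l<k}d_{jl}$ among all the remaining indices $j$. Let $s_k:=\min_{l<k}d_{kl}$ and $s_1:=\infty$. The sequence $s_k$ is nonincreasing.

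We first show that for all $i,j$, with $D:=d_{ij}$, there are an index $k$ and a number $s\in\{t_k,s_k\}$ such that
\begin{equation}\label{eq:event}
D/8\le s\le2D\qquad\text{and}\qquad d_{ik}\le2D .
\end{equation}
If $t_i\ge D/8$ or $t_j\ge D/8$, we take $k=i$ or $k=j$ accordingly, and $s=t_k$. Otherwise, consider the initial segment $P:=\{k:s_k\ge D/3\}$. There is $k'\in P$ with $d_{ik'}<D/3$: if $i\in P$ we can take $k'=i$, and if $i\notin P$ this is the greedy property. Likewise there is $k''\in P$ with $d_{jk''}<D/3$. By the triangle inequality, $k'\ne k''$ and $d_{k'k''}<5D/3$. Then $k=\max\{k',k''\}$ and $s=s_k$ satisfy \eqref{eq:event}.

Now let $x$ lie in no neck. Write $r=r(x)=t_i+|x-x_i|$. We claim that $r/10\le d_{ij}\le\Theta r$ for some $j$. Suppose not, and let $S:=\{j:d_{ij}<r/10\}$. Since $d_{ii}\le2r$, the set $S$ contains $i$. Also $\rho_S<r/5$ and $R_S>(\Theta-\frac1{10})r$, so $S$ is a cluster. But $\frac34r\le|x-a_S|\le\frac65r$, so that $x\in A_S$, a contradiction.

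By the claim and \eqref{eq:event}, the point $x$ belongs to one of the at most $2J$ sets
\[
\{x:|x-x_k|\le96s,\ r(x)\ge s/(2\Theta)\},\qquad s\in\{t_k,s_k\},\quad s<\infty .
\]
The integral of $r^{-N}$ over each of them is at most $C(N,\Theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H}, the first inequality]
We may assume that $\Lambda_\delta(u)<\infty$. Apply Proposition~\ref{prop:bad} with $\eta$ a small multiple of $\eta_0$, the multiple depending only on $N$. Note that $U(x,t)\to u(\infty)$ as $|x|+t\to\infty$. If $J=0$, the maps $\Pi(U(\cdot,t))$, $0\le t\le\infty$, form a homotopy from $u$ to a constant, and $\E(u)=0$.

Suppose that $J\ge1$, and take $\Theta=100$. By \eqref{eq:T}, the maps $\Pi(U(x,\tau\varepsilon r(x)))$, $0\le\tau\le1$, are well defined. They form a homotopy on $\Sp^N$ from $u$ to
\[
v(x):=\Pi\bigl(U(x,\varepsilon r(x))\bigr),\qquad\text{which satisfies}\qquad|\nabla v|\le C_N\,\eta/r .
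\]
By Proposition~\ref{prop:neck}(c), the energy of $v$ outside the necks is at most $CJ$. By (b),
\begin{equation}\label{eq:neckgrad}
|\nabla v(x)|\le C_N\,\eta/|x-a_S|\qquad\text{on }A_S .
\end{equation}

The neck of the full set $S$ is unbounded. Choose $R\ge\Theta\rho_S$ so large that $|v-u(\infty)|\le\eta$ for $|x-a_S|\ge R$. Interpolating linearly between $v$ and $u(\infty)$ on $R\le|x-a_S|\le2R$, and applying $\Pi$, we make $v$ constant for $|x-a_S|\ge2R$. This preserves the homotopy class, and \eqref{eq:neckgrad} still holds with a larger $C_N$. We let this neck end at radius $2R$.

We now modify $v$ neck by neck, treating each cluster after all its subclusters. On $A_S$ we use the conformal coordinates $x=a_S+e^\tau\omega$, with $\tau\in[\tau_1,\tau_2]$ and $\omega\in\Sp^{N-1}$. Here $\tau_2-\tau_1\ge\log(\Theta/8)>2$, and \eqref{eq:neckgrad} says that $v$ is $C_N\eta$-Lipschitz on this cylinder. Fix $e\in\Sp^{N-1}$. As $\Sp^{N-1}$ is connected, $|v(\tau,\omega)-v(\tau,e)|\le\pi C_N\eta\le\eta_0$. We may therefore replace $v$ on the neck by the homotopic map
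\[
\Pi\bigl((1-\chi(\tau))\,v(\tau,\omega)+\chi(\tau)\,v(\tau,e)\bigr),\qquad\chi(\tau):=\min\{1,\tau-\tau_1,\tau_2-\tau\}.
\]
Its energy on the two end pieces of length $1$ is bounded by a constant. On the middle piece it depends on $\tau$ only.

Next we lengthen the middle piece by a factor $T\ge1$. That is, we compose the map with a radial homeomorphism which is the identity outside the middle piece, affine in $\tau$ on the lengthened piece, and a dilation about $a_S$ inside it. The homotopy class does not change. By conformal invariance, neither does the energy away from the middle piece. The energy of the middle piece is multiplied by $T^{1-N}$, so it is at most $1$ when $T$ is large.

By Proposition~\ref{prop:neck}(a), this operation does not affect the necks still to be treated. After at most $2J$ steps we obtain a Lipschitz map on $\Sp^N$ that is homotopic to $u$ and has energy at most $CJ\le C\Lambda_\delta(u)$. Mollifying it and applying $\Pi$, we conclude that $\E(u)\le C\Lambda_\delta(u)$.
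\end{proof}

\begin{remark}\label{rem:fail}
Homotopy cannot be replaced by uniform approximation, even for real functions. Let $u(x):=\delta\min\{n,T^{-1}\log_+|x|\}$, with $n,T\ge1$. A direct computation gives $\Lambda_\delta(u)\le C\delta^NnTe^{-NT}$. On the other hand, every $v$ with $\|u-v\|_{L^\infty}\le n\delta/4$ satisfies $\int|\nabla v|^N\ge c\,\delta^NnT^{1-N}$. For each $n$, the ratio of the second quantity to the first tends to infinity with $T$.
\end{remark}

\section{Lifting a restriction on the estimate of the Hopf invariant}\label{sec:Hopf}

The critical fractional energies of a map $u\colon\Sp^N\to\Y$ are
\begin{equation}\label{eq:layer}
|u|_{W^{s,p}}^p:=\iint\frac{|u(x)-u(y)|^p}{|x-y|^{2N}}\dif x\dif y=p\int_0^\infty\delta^{p-N-1}\Lambda_\delta(u)\dif\delta ,
\end{equation}
where $0<s<1$ and $p=N/s$. On homotopy classes they are all equivalent.

\begin{corollary}\label{cor:frac}
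Let $N\ge2$, $0<s<1$ and $p=N/s$. For every continuous $u\colon\Sp^N\to\Y$,
\[
c\,\delta_0^{\,p-N}\E(u)\le(1-s)|u|_{W^{s,p}}^p,
\qquad
\inf_{v\simeq u}\,(1-s)|v|_{W^{s,p}}^p\le C(\diam\Y)^{p-N}\E(u),
\]
where $c$, $C$ and $\delta_0$ depend only on $N$ and $\Y$.
\end{corollary}

\begin{proof}
Note that $p/(p-N)=1/(1-s)$. For the first inequality, insert \eqref{eq:H} into \eqref{eq:layer} for $\delta\le\delta_0$. For the second, use \eqref{eq:BSVY} and the fact that $\Lambda_\delta(v)=0$ for $\delta\ge\diam\Y$.
\end{proof}

Now let $N=4n-1$ and $\Y=\Sp^{2n}$. The Hopf invariant of a smooth map satisfies
\begin{equation}\label{eq:Riv}
|H(v)|\le C\Bigl(\int_{\Sp^N}|\nabla v|^N\Bigr)^{1+1/N};
\end{equation}
see Rivi\`ere \cite{R} for $n=1$ and \cite{SVS} for all $n$. Schikorra and Van Schaftingen \cite{SVS} proved the fractional analogue of \eqref{eq:Riv} for $s\ge1-\frac1{4n}$. Their proof uses Whitehead's integral formula and estimates for Jacobians, and it left open both the smaller values of $s$ and the question of \cite{VS} about the gap potential. Both are settled by the following result.

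\begin{corollary}\label{cor:Hopf}
Let $n\ge1$ and $N=4n-1$. There is $\delta_0>0$ such that every continuous $u\colon\Sp^N\to\Sp^{2n}$ satisfies
\begin{align*}
|H(u)|&\le C(n)\,\Lambda_\delta(u)^{1+1/N}&&\text{for all }0<\delta\le\delta_0,\\
|H(u)|&\le C(n,s)\,|u|_{W^{s,N/s}}^{4n/s}&&\text{for all }0<s<1 .
\end{align*}
\end{corollary}

\begin{proof}
Since $H$ is a homotopy invariant, \eqref{eq:Riv} gives $|H(u)|\le C\E(u)^{1+1/N}$. Apply Theorem~\ref{thm:H} and Corollary~\ref{cor:frac}.
\end{proof}

\begin{remark}
The exponents are optimal. Compose a fixed smooth map of nonzero Hopf invariant with an $L$-Lipschitz self-map of $\Sp^{2n}$ of degree about $L^{2n}$. The result has Hopf invariant about $L^{N+1}$, whereas $\Lambda_\delta$ and $|u|_{W^{s,N/s}}^{N/s}$ are $O(L^N)$.

The same argument transfers any estimate of a homotopy invariant by $\int|\nabla v|^N$ to the gap potential and to all $s\in(0,1)$. This applies to the rational homotopy invariants of Hardt and Rivi\`ere \cite{HR}, for which fractional estimates were known for $s$ close to $1$ \cite{PS}.
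\end{remark}

\section{Removing an exponential from a weak-type extension estimate}\label{sec:ext}

A real function on $\R^N$ for which
\[
\G(u):=\iint\frac{|u(x)-u(y)|^{N+1}}{|x-y|^{2N}}\dif x\dif y
\]
is finite is the trace of a function on $\R^{N+1}_+$ with gradient in $L^{N+1}$. For maps into $\Y$, topology can obstruct this. Petrache and Rivi\`ere \cite{PR} repaired the statement in particular cases by passing to the Marcinkiewicz space $M^{N+1}$, where
\[
[F]_{M^{N+1}}^{N+1}:=\sup_{\lambda>0}\lambda^{N+1}\,|\{|F|>\lambda\}| .
\]
General targets were treated in \cite{PVS,BuVS}, with bounds that grow exponentially with the energy or the gap potential of $u$. In fact the growth is polynomial.

\begin{theorem}\label{thm:ext}
Let $N\ge2$. There are $\delta_0,C>0$, depending only on $N$ and $\Y$, such that for $0<\delta\le\delta_0$ every measurable $u\colon\R^N\to\Y$ with $\G(u)<\infty$ is the trace of a map $W\colon\R^{N+1}_+\to\Y$ that is locally Lipschitz outside finitely many points and satisfies
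\[
[\nabla W]_{M^{N+1}}^{N+1}\le C\bigl(\G(u)+\Lambda_\delta(u)^{N+2}\bigr).
\]
In particular, taking $\delta=\delta_0$, the left-hand side is at most $C(\G(u)+\G(u)^{N+2})$.
\end{theorem}

\begin{proof}
We have $\Lambda_\delta(u)\le\G(u)/\delta$. By \eqref{eq:osc}, Jensen's inequality and Fubini's theorem, $\int|\nabla U|^{N+1}\le C\G(u)$. Apply Proposition~\ref{prop:bad} with $\eta=\eta_0$. If $J=0$, take $W=\Pi\circ U$. Otherwise, set
\[
\kappa:=1+3/\varepsilon,\qquad\Theta:=100\kappa/\varepsilon ,
\]
and consider the corresponding clusters. We shall modify $\Pi\circ U$ on one compact block for each cluster.

\emph{Step 1. The blocks.} The \emph{children} of a cluster $S$ are its maximal proper subclusters. Let $r_S(x)$ be the least of the numbers
\[
t_i+|x-x_i|\quad(i\in S\text{ in no child}),\qquad R_{S'}+|x-a_{S'}|\quad(S'\text{ a child of }S).
\]
Then $r_S$ is $1$-Lipschitz and $r_S\ge r$. By Proposition~\ref{prop:neck}(a) and (b),
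\begin{equation}\label{eq:rS}
|x-a_S|-\rho_S\le r_S(x)\le|x-a_S|+2\rho_S,\qquad r_S\ge R_{S'}/2\ \text{ on }B_{S'}\text{ for each child }S' .
\end{equation}
Put $\varrho_S:=\varepsilon r_S$ and
\[
D_S:=\{(x,t):\varrho_S(x)\le t\le2\rho_S\},\qquad Z_S:=\bar B(a_S,\kappa\rho_S)\times[2\rho_S,4\rho_S].
\]
The block of $S$ is $D_S\cup Z_S$. By \eqref{eq:rS}, we have $|x-a_S|<\kappa\rho_S$ on $D_S$. The block, and the graph $\Gamma_S$ of $\varrho_S$ over $B(a_S,2\kappa\rho_S)$, are both contained in
\[
H_S:=\{(x,t):t+|x-a_S|\le3\kappa\rho_S\}.
\]
Note that $3\kappa\rho_S<\varepsilon R_S/4$.

If $S'$ is a child of $S$, then $H_{S'}\subseteq H_S$, and by \eqref{eq:rS} the set $H_{S'}$ lies strictly below both the graph of $\varrho_S$ and $Z_S$. If $S$ and $S'$ are disjoint, then so are $H_S$ and $H_{S'}$. Hence the blocks are pairwise disjoint.

By \eqref{eq:T}, each box $T_i$ lies in the interior of $D_S$, where $S$ is the smallest cluster containing $i$. By \eqref{eq:T} and Proposition~\ref{prop:neck}(b), the set $H_S$ meets no box $T_j$ with $j\notin S$. It follows that $\Gamma_S$ and $Z_S$ meet no box. So $\Pi\circ U$ is defined, with $|\nabla(\Pi\circ U)|\le C/t$, on $\Gamma_S$, on $Z_S$ and outside the blocks. We set $W:=\Pi\circ U$ outside the blocks. This includes all sufficiently small $t$, so $W$ will have trace $u$.

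\emph{Step 2. The size of the blocks.} Let
\[
V_S:=\int_{B(a_S,3\kappa\rho_S)}\varrho_S^{-N}.
\]
By \eqref{eq:rS}, $V_S\ge c>0$. Again by \eqref{eq:rS}, the region $|x-a_S|\ge2\rho_S$ and the ball of each child contribute at most a constant each to $V_S$. What remains of the domain of integration meets no neck, and these remainders are disjoint for distinct clusters. Since $r_S\ge r$, Proposition~\ref{prop:neck}(a) and (c) give
\begin{equation}\label{eq:V}
\sum_SV_S\le CJ .
\end{equation}

\emph{Step 3. Filling a block.} Fix $S$ and drop it from the notation. On $B(a,2\kappa\rho)$, the map $f(x):=\Pi(U(x,\varrho(x)))$ satisfies $|\nabla f|\le C/\varrho$. We extend it upwards by reparametrizing each coordinate separately, in the manner of the rank-space reduction of computational geometry.

Write $x=(x^1,\dots,x^N)$. For $1\le j\le N$, let $w_j(s)$ be the integral of $\varrho^{-N}$ over the slice $B(a,3\kappa\rho)\cap\{x^j=s\}$. The function $w_j$ is continuous and has integral $V$. If $y\in B(a,2\kappa\rho)$, then $B(y,\varrho(y))\subseteq B(a,3\kappa\rho)$, and $\varrho\le2\varrho(y)$ on this ball. Consequently
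\begin{equation}\label{eq:w}
w_j(y^j)\ge c/\varrho(y).
\end{equation}
Let $P_j(s):=V^{-1}\int_{-\infty}^sw_j$, which is nondecreasing with values in $[0,1]$. Define $\psi=\psi(x,t)\in\R^N$ by the equations
\[
\psi^j+t\,P_j(\psi^j)=x^j,\qquad1\le j\le N .
\]
Then $|\psi-x|\le\sqrt N\,t$. In particular, for $(x,t)\in D$, the segment $[x,\psi]$ lies in $B(a,2\kappa\rho)$. Implicit differentiation gives $|\nabla\psi^j|\le2/(1+tP_j'(\psi^j))$. By \eqref{eq:w},
\begin{equation}\label{eq:psi}
|\nabla\psi|\le C\min\{1,\,V\varrho(\psi)/t\}\qquad\text{on }D .
\end{equation}
On $D$ we define
\[
W(x,t):=f\bigl(x+\theta(x,t)\,(\psi(x,t)-x)\bigr),\qquad\theta(x,t):=\min\Bigl\{1,\frac t{\varrho(x)}-1\Bigr\}.
\]
This agrees with $\Pi\circ U$ on the graph of $\varrho$.

Where $t\le2\varrho(x)$, the argument of $f$ has bounded gradient. As $\varrho$ is $\varepsilon$-Lipschitz and $\varepsilon\sqrt N<\frac14$, the value of $\varrho$ at that argument is at least $\varrho(x)/2$. So $|\nabla W|\le C/t$ there. Where $t\ge2\varrho(x)$, we have $W=f\circ\psi$, and \eqref{eq:psi} gives $|\nabla W|\le CV/t$. Thus $|\nabla W|\le CV/t$ on all of $D$, and
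\[
\int_D|\nabla W|^{N+1}\le CV^{N+1}\int_{B(a,\kappa\rho)}\int_{\varrho(x)}^\infty\frac{\dif t}{t^{N+1}}\dif x\le CV^{N+2}.
\]

On $\partial Z\setminus D$ we put $W:=\Pi\circ U$. Then $W$ is $CV/\rho$-Lipschitz on $\partial Z$. Extend it to $Z$ so that it is constant along the rays from the centre $z_0$ of $Z$. This gives $|\nabla W(z)|\le CV/|z-z_0|$ on $Z$, and hence $[\mathbf 1_Z\nabla W]_{M^{N+1}}^{N+1}\le CV^{N+1}$.

\emph{Step 4. Conclusion.} Distribution functions add over disjoint sets. Using $V_S\ge c$ and \eqref{eq:V}, we obtain
\[
[\nabla W]_{M^{N+1}}^{N+1}\le C\G(u)+C\sum_SV_S^{N+2}\le C\G(u)+CJ^{N+2}.
\]
The bound $J\le C\Lambda_\delta(u)$ completes the proof.
\end{proof}

We do not know the optimal exponent of $\Lambda_\delta(u)$ in Theorem~\ref{thm:ext}.

\end{document}
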